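\documentclass{amsart}
\usepackage{amssymb,latexsym,amsfonts}
\def\R{\mathbb R}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\osc{\operatorname{osc}}
\def\Mod{\operatorname{mod}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]

\begin{document}
\title[Value distribution and escaping points in a tract]{Value distribution and escaping points in a tract of a quasiregular mapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Rickman's Picard theorem and defect relation for a $K$-quasiregular mapping of $\R^N$ hold separately in each component of the preimage of an arbitrary domain, with a constant of order at most $K^{2-2/N}$. This gives a substitute for the Wiman-Valiron theory in a direct tract. We deduce that every transcendental direct tract contains an unbounded connected set of fast escaping points whose orbits never leave it, and an orbit which at each step attains the maximum modulus of the tract up to a constant factor. This answers a question of Bergweiler and Rempe. We also answer a question of Bergweiler, Fletcher, Langley and Meyer on mappings defined only near infinity.
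\end{abstract}
\maketitle

\section{Introduction}

Much of the work on the iteration of a transcendental entire function $f$ concerns its escaping set
$$
I(f)=\{x: f^k(x)\to\infty \hbox{ as } k\to\infty\}.
$$
Eremenko \cite{Er} showed that this set is never empty, by using the Wiman-Valiron theory to construct an orbit with $|f^{k+1}(z)|\sim M(|f^k(z)|,f)$, where $M(r,f)$ is the maximum modulus. It is now known that $I(f)$ always has an unbounded component \cite{RS}, but may have bounded components as well \cite{MRW}. Bergweiler, Rippon and Stallard \cite{BRS} found that the Wiman-Valiron theory can be developed inside a single direct tract, with no reference to the behaviour of $f$ elsewhere. They deduced that each such tract contains an unbounded connected set of escaping points.

For quasiregular mappings in $\R^N$ the escaping set was first studied by Bergweiler, Fletcher, Langley and Meyer \cite{BFLM}. They proved that $I(f)$ is non-empty if $f$ is $K$-quasiregular near infinity and $\liminf_{r\to\infty}M(r,f)/r$ is large enough in terms of $N$ and $K$, and that $I(f)$ has an unbounded component if $f$ is also entire. The fast escaping set and the Julia set were treated subsequently in \cite{BDF,BN}. This theory rests on Rickman's Picard theorem \cite{Ri80} and Miniowitz' normality criteria \cite{Min}, which require $f$ to be given on whole balls or rings, and two questions have remained open. The authors of \cite{BFLM} asked whether the unbounded component still exists when $f$ is defined only near infinity, and thought this unlikely. Bergweiler and Rempe \cite[Question 10.1]{BR} ask whether a tract of a quasiregular mapping of transcendental type must contain an escaping point whose orbit stays in the tract.

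Both questions turn out to have positive answers. Our main result is that the value distribution theory itself can be carried out within one tract, and indeed within one component of the preimage of any domain.

Let $N\geq2$ and let $G\subseteq\R^N$ be a non-empty open set. Let $f$ be non-constant and $K$-quasimeromorphic on some domain containing $G$, and suppose that $f$ maps $G$ into a domain $V\subseteq\overline{\R^N}$. Preimages will be taken in $G$. We call $f:G\to V$ \emph{locally proper} if $f^{-1}(E)$ is closed in $\R^N$ for every compact $E\subseteq V$, and \emph{proper} if these preimages are compact. In particular, a quasimeromorphic mapping of $\R^N$ is locally proper on each component of the full preimage of any domain $V$.

\begin{thm}\label{thm1}
There exists an integer $q=q(N,K)\leq C(N)K^{2-2/N}$ with the following property. If $f:G\to V$ is $K$-quasimeromorphic and locally proper, then one of the following holds.\\
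(a) The mapping $f:G\to V$ is proper.\\
(b) The set $G$ contains all $x$ of large modulus, and $f(x)$ tends to a point of $V$ as $x\to\infty$.\\
(c) Every value in $V$, with at most $q$ exceptions, is taken infinitely often in $G$.
\end{thm}

The case $V=\overline{\R^N}$ is Rickman's Picard theorem, which Holopainen and Rickman \cite{HR} extended to mappings of all of $\R^N$ into manifolds with many ends. For meromorphic functions in the plane Theorem \ref{thm1} holds with $q=2$, and goes back to Heins \cite{Hei}; see also \cite{Bol,Her}. For $N\geq3$ the number $q$ must tend to infinity with $K$ \cite{Ri85,DP}. We do not know whether the exponent $2-2/N$ can be lowered.

Recall that $a$ is a direct asymptotic value of $f$ if some component of the preimage of some ball about $a$ contains no $a$-point. The following extends theorems of Heins \cite{Hei}, Herring \cite{Her} and Bolsch \cite{Bol} to all dimensions.

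\begin{cor}\label{cor1}
Let $f$ be $K$-quasimeromorphic on $\R^N$, with an essential singularity at infinity. Then $f$ has at most countably many direct asymptotic values. If $f$ has no poles, and $U$ and $V$ are components of the complement of the Julia set with $f(U)\subseteq V$, then $V\setminus f(U)$ has at most $q$ points.
\end{cor}

Theorem \ref{thm1} will follow from a second main theorem. For this we take $V\subseteq\R^N$, and fix $z\in\R^N$ and a closed ball $\Delta\subseteq V$. Let $n(r,y)$ be the number of $y$-points of $f$ in $G\cap B(z,r)$, counted with multiplicity, and let $A(r)$ be the mean of $n(r,y)$ over $y\in\Delta$.

\begin{thm}\label{thm2}
There exists $C_0\geq1$, depending only on $N$, with the following property. Let $f:G\to V$ be $K$-quasiregular and locally proper, and let $a_1,\ldots,a_p\in V$ be distinct. Then
\begin{equation}
\sum_{j=1}^p\bigl(A(r)-n(r+\rho,a_j)\bigr)^+\leq C_0K^{2-2/N}A(r+\rho)+C'\left(\frac r\rho\right)^N
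\label{smt}
\end{equation}
for $0<\rho\leq r$, where $C'$ depends only on $N$, $K$, $V$, $\Delta$ and the $a_j$. If $A(r)$ is unbounded then
\begin{equation}
\limsup_{r\to\infty,\ r\notin E}\ \sum_{j=1}^p\left(1-\frac{n(r,a_j)}{A(r)}\right)^+\leq C_0K^{2-2/N},
\label{defect}
\end{equation}
where $E$ has finite logarithmic measure and does not depend on the $a_j$.
\end{thm}

We shall see that $A(r)$ is unbounded unless (a) or (b) holds. For mappings defined on the whole space, (\ref{defect}) is Rickman's defect relation \cite{Ri81}, \cite[Chapter V]{Ri}, with an explicit constant. The plan of lifting radial segments and decomposing a large ball into small ones is Rickman's. The use of disjoint level sets of the functions $\log(1/|f-a_j|)$ comes from Eremenko and Lewis \cite{EL} and Bonk and Poggi-Corradini \cite{BPC}. The key step here is Lemma \ref{key}. It bounds the loss of $a$-points in a ball by a quantity proportional to the volume of the preimage of a neighbourhood of $a$, and it involves no other part of the target. Neither Rickman's theorems on omitted values nor normal families are used.

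We turn to the dynamics. Call $G\neq\R^N$ a \emph{direct tract} of $f$, with boundary value $R>0$, if $R<|f|<\infty$ on $G$ and $|f(x)|\to R$ as $x$ tends to any finite boundary point of $G$. We allow $G$ to be disconnected. Thus for entire $f$ the set where $|f|>R$ is a direct tract, and so is each of its components. Put
$$
u=|f| \hbox{ on } G,\quad u=R \hbox{ on } \R^N\setminus G,\quad M(r)=\max\{u(x):|x|=r\}.
$$
The mapping $f:G\to\{y:R<|y|\leq\infty\}$ is locally proper and omits $\infty$, so that (a) fails. We call the tract \emph{transcendental} if (b) fails too. This is so if the complement of $G$ is unbounded, or if $f$ has an essential singularity at infinity.

\begin{thm}\label{thm3}
Given $\beta\geq2$ and $\varepsilon>0$, there exists $\Lambda>1$, depending only on $N$, $K$, $\beta$ and $\varepsilon$, with the following property. Let $G$ be a direct tract of a $K$-quasiregular mapping $f$, and suppose that
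$$
0<\rho\leq r/2,\quad M(r)\geq\Lambda M(r-\rho),\quad x_r\in G,\quad |x_r|=r,\quad |f(x_r)|=M(r).
$$
Then $f(G\cap B(x_r,5\rho))$ covers the ring $\{y:M(r)/\beta\leq|y|\leq\beta M(r)\}$, apart from at most $q$ balls of radius $\varepsilon M(r)$. If $G$ is transcendental then
\begin{equation}
\lim_{r\to\infty}\frac{M(\theta r)}{M(r)}=\infty\quad\hbox{for every}\quad\theta>1,
\label{growth}
\end{equation}
so that this applies for all large $r$, with $\rho=o(r)$.
\end{thm}

For entire mappings and the maximum modulus over the whole sphere, (\ref{growth}) is in \cite{Ber}, and it was shown in \cite{BDF} that the image of a ring covers some large ring. Theorem \ref{thm3} locates the covering at the maximum modulus point and at the level $M(r)$, as the Wiman-Valiron theory does. It gives no asymptotic formula for $f$, but it suffices for Eremenko's construction.

\begin{thm}\label{thm4}
Let $G$ be a transcendental direct tract of a $K$-quasiregular mapping $f$, and let $t>R$ be so large that $M(r)>r$ for $r\geq t$. Then
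$$
X(t)=\{x: f^k(x)\in G \hbox{ and } |f^k(x)|\geq M^k(t) \hbox{ for all } k\geq0\}
$$
is a non-empty closed subset of $I(f)$, all of whose components are unbounded. It contains a point $x$ such that
\begin{equation}
|f^{k+1}(x)|\geq\delta M(|f^k(x)|)\quad\hbox{for all}\quad k\geq0,
\label{erem}
\end{equation}
where $\delta>0$ depends only on $N$ and $K$.
\end{thm}

This answers the question from \cite{BR}. Finally, for tracts which need not be transcendental, we have the following by a more elementary argument.

\begin{thm}\label{thm5}
There exists $C_1$, depending only on $N$, with the following property. If $G$ is a direct tract of a $K$-quasiregular mapping $f$, and
\begin{equation}
\liminf_{r\to\infty}\frac{M(r)}{r}\geq\exp\bigl(C_1K^{1/N}\bigr),
\label{J}
\end{equation}
then $I(f)$ contains an unbounded closed connected set whose orbit stays in $G$.
\end{thm}

If $f$ is $K$-quasiregular on a domain containing $\{x:|x|\geq R_0\}$, and $M(r,f)$ satisfies (\ref{J}), we may take $R>M(R_0,f)$ and $G=\{x:|x|>R_0,\ |f(x)|>R\}$. So $I(f)$ has an unbounded component, which answers the question from \cite{BFLM}. In \S\ref{exa} we show that the exponent $1/N$ in (\ref{J}) is best possible, and that $\delta$ in (\ref{erem}) cannot be chosen independently of $K$.

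\section{Theorems of Rickman and V\"ais\"al\"a}\label{tools}

We refer to \cite{Ri} for quasiregular mappings, the local index $i(x,f)$, and the modulus $\Mod\Gamma$ of a path family. Here $K$-quasiregular means that the inner and outer dilatations are at most $K$. Non-constant quasiregular mappings are open and discrete. We write $B(x,r)$ and $S(x,r)$ for open balls and spheres, $|E|$ for the measure of $E$, and $\omega$ for the area of the unit sphere. The letters $C$ and $c$ denote positive constants depending only on $N$, not always the same, while $C'$ may depend on further data. Put
$$
\kappa=K^{2-2/N}.
$$

In \S\S\ref{tools}--\ref{pf2} we assume that $V\subseteq\R^N$ and that $f:G\to V$ is $K$-quasiregular and locally proper. For a bounded set $U$ and $y\in V$, the sum
$$
n(U,y)=\sum_{x\in U\cap f^{-1}(y)}i(x,f)
$$
is finite. Denote by $\nu(U,a,t)$ its mean over $y\in S(a,t)$, and by $A_\Delta(U)$ its mean over a closed ball $\Delta\subseteq V$. The change of variables formula \cite[Proposition I.4.14]{Ri} gives
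$$
A_\Delta(U)=\frac1{|\Delta|}\int_{U\cap f^{-1}(\Delta)}J_f ,
$$
so that $A_\Delta$ is a locally finite, absolutely continuous measure.

A \emph{lift} of a path $\gamma:[0,1]\to V$ is a path $\alpha$ in $G$, defined on an initial subinterval of $[0,1]$, with $f\circ\alpha=\gamma$ there. It is \emph{complete} if it is defined on $[0,1]$. Lifts of $\gamma$ are called \emph{separate} if, for each $t$ and $x$, at most $i(x,f)$ of them satisfy $\alpha(t)=x$.

\begin{lem}\label{lift}
If $U$ is bounded, then every path $\gamma$ in $V$ has $n(U,\gamma(0))$ separate lifts starting in $U$, each of which either is complete or tends to infinity.
\end{lem}

Indeed, Rickman's path lifting theorem \cite[Theorem II.3.2]{Ri} provides this number of separate maximal lifts. A maximal lift which is not complete leaves every compact subset of $G$. Since it lies in the closed set $f^{-1}(\gamma)\subseteq G$, it tends to infinity.

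Lifting a path and its reverse gives the following consequence, for a bounded open set $U$ and a domain $W\subseteq V$:
\begin{equation}
\hbox{if } f(G\cap\partial U)\cap W=\emptyset \hbox{ then } n(U,y) \hbox{ is constant for } y\in W.
\label{const}
\end{equation}
The second tool is V\"ais\"al\"a's inequality \cite[Theorem II.9.1]{Ri}.

\begin{lem}\label{vais}
If each path in a family $\Gamma'$ has $m$ separate lifts belonging to a family $\Gamma$, then $m\Mod\Gamma'\leq K\Mod\Gamma$.
\end{lem}

We also need two standard estimates. If $\phi$ is Lipschitz and piecewise smooth on $V$, and $h=\phi\circ f$, then the distortion inequality and a change of variables give
\begin{equation}
\int_{G\cap U}|\nabla h|^N\leq K\int_V|\nabla\phi(y)|^Nn(U,y)\,dy.
\label{energy}
\end{equation}
If $\phi$ has compact support in $V$ then $h$, extended by $0$, is continuous and belongs to $W^{1,N}_{\rm loc}(\R^N)$, because $f$ is locally proper. For any continuous $h\in W^{1,N}_{\rm loc}(\R^N)$, the Sobolev embedding theorem in dimension $N-1$ gives
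\begin{equation}
(\osc_\Sigma h)^N\leq Cd\int_\Sigma|\nabla h|^N
\label{osc}
\end{equation}
for almost every sphere about a given point and every cap $\Sigma$ of radius $d$ on it, the whole sphere included.

\section{Two lemmas needed for Theorem \ref{thm2}}

We shall use families of disjoint segments $\gamma_\xi$, $\xi\in\Xi$, of two kinds. In the radial case $\Xi$ is the unit sphere with normalised measure, $\gamma_\xi$ runs from $a+t_0\xi$ to $a+t_1\xi$, where $t_0,t_1>0$, and $\eta=|\log(t_1/t_0)|^{N-1}/\omega$. In the parallel case $\Xi$ is a ball in a hyperplane orthogonal to a vector $v$, with $(N-1)$-dimensional measure, $\gamma_\xi$ runs from $\xi$ to $\xi+v$, and $\eta=|v|^{N-1}$. In both cases H\"older's inequality gives, for Borel functions $g\geq0$,
\begin{equation}
\int_\Xi\Bigl(\int_{\gamma_\xi}g\,ds\Bigr)^Nd\xi\leq\eta\int_{\R^N}g^N .
\label{holder}
\end{equation}
The first lemma is a form of \cite[Lemma IV.1.1]{Ri} which keeps track of volume. An asterisk indicates an outer measure or upper integral.

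\begin{lem}\label{count}
Let $U=B(z,r)$ and $U'=B(z,r+\rho)$, and let the $\gamma_\xi$ lie in a compact set $X\subseteq V$. Let $\ell(\xi)$ be the greatest number of separate lifts of $\gamma_\xi$ which start in $U$ and leave $U'$. Then
$$
\int_\Xi^*\ell(\xi)\,d\xi\leq K\eta\rho^{-N}|U'\cap f^{-1}(X)| .
$$
\end{lem}
\begin{proof}
For a Borel set $Y\subseteq\Xi$, let $Y'$ be the set of points of $U'$ which $f$ maps into $\bigcup_{\xi\in Y}\gamma_\xi$, and put $\mu(Y)=K\eta\rho^{-N}|Y'|$. Since the segments are disjoint, $\mu$ is a finite measure.

Let $E_m=\{\xi:\ell(\xi)\geq m\}$. By (\ref{holder}), the family of $\gamma_\xi$ with $\xi\in E_m\cap Y$ has modulus at least $|E_m\cap Y|^*/\eta$. The function equal to $1/\rho$ on $Y'$ and $0$ elsewhere is admissible for those lifts of these segments which start in $U$ and leave $U'$. So Lemma \ref{vais} gives
$$
m|E_m\cap Y|^*\leq\mu(Y).
$$
Choose Borel hulls $H_1\supseteq H_2\supseteq\cdots$ of the sets $E_m$. Then $m|H_m\cap Y|\leq\mu(Y)$ for all Borel $Y$. In particular $\bigcap H_m$ is a null set, and
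$$
\int_\Xi^*\ell\,d\xi\leq\sum_{m\geq1}m|H_m\setminus H_{m+1}|\leq\sum_{m\geq1}\mu(H_m\setminus H_{m+1})\leq\mu(\Xi).
$$
\end{proof}

Those lifts in Lemma \ref{lift} which do not leave $U'$ are complete, and so
\begin{equation}
n(U,\gamma_\xi(0))\leq n(U',\gamma_\xi(1))+\ell(\xi).
\label{point}
\end{equation}
In the radial case integration yields
\begin{equation}
\nu(U,a,t_0)\leq\nu(U',a,t_1)+CK\left|\log\frac{t_1}{t_0}\right|^{N-1}\frac{|U'\cap f^{-1}(X)|}{\rho^N}.
\label{radial}
\end{equation}

\begin{lem}\label{compare}
If $\Delta$ and $\Delta'$ are closed balls in $V$ then
$$
A_\Delta(B(z,r))\leq A_{\Delta'}(B(z,r+\rho))+C'(r/\rho)^N\quad\hbox{for}\quad 0<\rho\leq r.
$$
Here $C'$ may be chosen as follows. Join the centres by a polygonal path in $V$, and let $s>0$ be at most the two radii and less than the distance from the path to $\partial V$. Then $C'$ depends only on $N$, $K$, $s$ and upper bounds for the radii and for the number and lengths of the edges.
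\end{lem}
\begin{proof}
If the balls are concentric, with radii $s_0$ and $s_1$, apply (\ref{radial}) with $t_1=t_0s_1/s_0$ and average over $t_0\in(0,s_0)$ with weight $Nt_0^{N-1}s_0^{-N}$. If $\Delta'=\Delta+v$ and the convex hull of the two balls lies in $V$, apply (\ref{point}) and Lemma \ref{count} to the slices of $\Delta$ orthogonal to $v$, and integrate. In both cases the volume is estimated by $|U'|\leq Cr^N$.

In general, shrink $\Delta$ to radius $s$, translate it along the edges of the path, and expand it to $\Delta'$. The increment $\rho$ is shared equally among these steps.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{pf2}

Let $\Delta=\overline{B(a,s)}\subseteq V$. For a function $\ell\geq0$ on $\Delta$, write
$$
\langle\ell\rangle=\int_{(0,s)}^*\Bigl(\int_{S(0,1)}^*\ell(a+t\xi)\,d\xi\Bigr)\frac{Nt^{N-1}}{s^N}\,dt .
$$
This is monotone and subadditive in $\ell$, and is the mean over $\Delta$ when $\ell$ is a Borel function.

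\begin{lem}\label{key}
Fix $w\in\R^N$ and $\sigma>0$, and put
$$
B_t=B(w,t\sigma),\quad m=\sigma^{-N}|B_4\cap f^{-1}(\Delta)|.
$$
For $y\in\Delta$, let $\ell(y)$ be the greatest number of separate lifts of the segment from $y$ to $a$ which start in $B_1$ and leave $B_3$. Then
$$
\langle\ell\rangle\leq Cm\bigl(K+\kappa A_\Delta(B_4)\bigr).
$$
\end{lem}
\begin{proof}
We may assume that $w=0$ and $\sigma=1$. Write $A=A_\Delta(B_4)$, and let $c_1>0$ be a small constant depending only on $N$. Since $\ell(y)\leq n(B_1,y)$, we always have $\langle\ell\rangle\leq A$. This proves the lemma if $m\geq c_1/\kappa$, and also if $m=0$, since then $A=0$. So assume that
\begin{equation}
0<m<c_1/\kappa .
\label{small}
\end{equation}

Let $\lambda\geq1$, and suppose that $S(0,2)$ can be joined to $S(0,3)$ by a path in $G$ on which $|f-a|\leq se^{-\lambda}$. We shall bound $\lambda$ by estimating the energy of
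$$
h=\min\left\{1,\frac1\lambda\log^+\frac s{|f-a|}\right\},
$$
extended by $0$ outside $G$.

Each sphere $S(0,t)$ with $2<t<3$ contains a point where $h=1$. For all $t$ in a subset of $(2,3)$ of measure at least $1/2$, the part of $S(0,t)$ where $h>0$ has area at most $2m$. For these $t$, a cap of area $3m$ centred at a point where $h=1$ contains a zero of $h$. Such a cap exists because $c_1$ is small, and its radius is at most $Cm^{1/(N-1)}$. Hence (\ref{osc}) gives
\begin{equation}
\int_{B_3}|\nabla h|^N\geq c\,m^{-1/(N-1)} .
\label{lower}
\end{equation}

On the other hand, for $0<\tau<\lambda$ and $0<t<s$ it follows from (\ref{radial}) that
$$
\nu(B_3,a,se^{-\tau})\leq\nu(B_4,a,t)+CKm\left(\lambda+\log\frac st\right)^{N-1}.
$$
Averaging over $t$ with weight $Nt^{N-1}s^{-N}$, we find that the left side is at most $A+CKm\lambda^{N-1}$. So (\ref{energy}) gives
\begin{equation}
\int_{B_3}|\nabla h|^N\leq\frac{K\omega}{\lambda^N}\int_0^\lambda\nu(B_3,a,se^{-\tau})\,d\tau\leq CK\lambda^{1-N}A+CK^2m .
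\label{upper}
\end{equation}
By (\ref{small}) we have $K^2m^{N/(N-1)}=(\kappa m)^{N/(N-1)}<c_1^{N/(N-1)}$. Hence, for small $c_1$, the last term in (\ref{upper}) is at most half of the right side of (\ref{lower}). We conclude that
$$
\lambda^{N-1}\leq C_2Km^{1/(N-1)}A,
$$
where $C_2$ depends only on $N$.

Now define $\lambda$ by
$$
\lambda^{N-1}=1+C_2Km^{1/(N-1)}A ,
$$
so that no path of the above kind exists. Consider a lift of the segment from $y$ to $a$ which starts in $B_1$ and leaves $B_3$. It must leave $B_2$ by the time its image reaches $a+e^{-\lambda}(y-a)$, since otherwise its remaining part would contain such a path. Applying Lemma \ref{count} to these initial segments, for each fixed $|y-a|$, gives
$$
\langle\ell\rangle\leq CK\lambda^{N-1}m\leq CKm+CK^2m^{1/(N-1)}mA .
$$
Finally, $K^2m^{1/(N-1)}\leq K^2\kappa^{-1/(N-1)}=\kappa$ by (\ref{small}).
\end{proof}

To prove Theorem \ref{thm2}, let $\Delta$ again be the reference ball, and choose disjoint closed balls $\Delta_j\subseteq V$ centred at the $a_j$. Put $\sigma=\rho/6$, and let $Z$ be a maximal subset of $B(z,r+\sigma)$ whose points are at mutual distance at least $\sigma$. Then $Z$ has at most $C(r/\rho)^N$ points, and the balls $B(w,\sigma)$ with $w\in Z$ cover $B(z,r+\sigma)$. The balls $B(w,5\sigma)$ lie in $B(z,r+\rho)$, and no point belongs to more than $C$ of them. Let $\ell_{j,w}$ and $m_{j,w}$ be the quantities of Lemma \ref{key} for $\Delta_j$ and $w$.

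For $y\in\Delta_j$, take the $n(r+\sigma,y)$ separate lifts of the segment from $y$ to $a_j$ given by Lemma \ref{lift}. Each starts in some $B(w,\sigma)$. If it does not leave $B(w,3\sigma)$ then it is complete, and ends at an $a_j$-point in $B(z,r+\rho)$. Therefore
$$
n(r+\sigma,y)\leq n(r+\rho,a_j)+\sum_{w\in Z}\ell_{j,w}(y).
$$
Taking means over $\Delta_j$ and using Lemma \ref{compare}, we obtain
\begin{equation}
\bigl(A(r)-n(r+\rho,a_j)\bigr)^+\leq\sum_{w\in Z}\langle\ell_{j,w}\rangle+C'(r/\rho)^N .
\label{onej}
\end{equation}
Since the $\Delta_j$ are disjoint, we have $\sum_jm_{j,w}\leq C$ for each $w$. Lemma \ref{compare} also gives $A_{\Delta_j}(B(w,4\sigma))\leq A_\Delta(B(w,5\sigma))+C'$. Hence Lemma \ref{key} yields
$$
\sum_{j=1}^p\langle\ell_{j,w}\rangle\leq C\kappa A_\Delta(B(w,5\sigma))+C'.
$$
Summing over $w$ and using (\ref{onej}) proves (\ref{smt}). Note that $C'$ depends only on $N$, $K$, $p$ and the constants of Lemma \ref{compare} for $\Delta$ and the $\Delta_j$.

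Now let $A(r)$ be unbounded. Since it is continuous and non-decreasing, for $k\geq2$ there is a least $r_k$ with $A(r_k)=k^{4N}$. The union $E$ of the intervals $[r_k,r_k/(1-k^{-2})]$ has finite logarithmic measure. For $r\in[r_k,r_{k+1})\setminus E$ put $\rho=r/k^2$. Then $r-\rho\geq r_k$, and as $r\to\infty$ we have
$$
A(r-\rho)=(1-o(1))A(r),\quad (r/\rho)^N=k^{2N}=o(A(r)).
$$
Applying (\ref{smt}) with $r-\rho$ in place of $r$ gives (\ref{defect}). This completes the proof of Theorem \ref{thm2}.

\section{Proof of Theorem \ref{thm1}}

Let $q$ be the least integer with
\begin{equation}
q\geq2^{N+1}C_0\kappa .
\label{qdef}
\end{equation}
The factor $2^{N+1}$ will be needed only in \S\ref{wv}. Assume that (a) and (b) fail, and that the distinct values $a_1,\ldots,a_p\in V$ are each taken finitely often. We must show that $p\leq q$.

If $V=\overline{\R^N}$ then $G=\R^N$. In this case delete from $V$ a point other than the $a_j$, and delete its preimages from $G$. Then (a) and (b) still fail, since either would force $f$ to have a limit at infinity. After a M\"obius transformation of the target we may therefore assume that $V\subseteq\R^N$. If $A(r)$ is unbounded then (\ref{defect}) gives $p\leq C_0\kappa$, so the theorem follows from the next lemma.

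\begin{lem}
If $A(r)$ is bounded then (a) or (b) holds.
\end{lem}
\begin{proof}
By Lemma \ref{compare} with $\rho=r$, the total number $n(y)$ of $y$-points in $G$ is locally integrable on $V$. Suppose that (a) fails. Since $f$ is locally proper, there exist $x_m\to\infty$ in $G$ with $f(x_m)\to a\in V$.

Take any closed ball $D=\overline{B(a,s)}\subseteq V$, and a smooth function $\phi$ which is $1$ on $B(a,s/2)$ and $0$ outside $D$. By (\ref{energy}), the function $h=\phi\circ f$, extended by $0$, has $\nabla h\in L^N(\R^N)$. So (\ref{osc}) gives an increasing sequence $r_k\to\infty$ such that the oscillation of $h$ on $S(0,r_k)$ is less than $1$. Passing to a subsequence, we have either $h<1$ on all these spheres, or $h>0$ on all of them. Let $U_k=\{x:r_k<|x|<r_{k+1}\}$.

In the first case $n(U_k,y)$ is constant on $B(a,s/2)$, by (\ref{const}). It is positive for infinitely many $k$, because of the points $x_m$. This contradicts the local integrability of $n(y)$.

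So the spheres lie in $G$ and are mapped into $D$. By (\ref{const}), $n(U_k,y)$ is constant on the domain $V\setminus D$, and by local integrability it vanishes there for all large $k$. For these $k$, the non-empty set $G\cap U_k=f^{-1}(D)\cap U_k$ is both open and closed in $U_k$, and so equals $U_k$. Thus all $x$ of large modulus lie in $G$ and are mapped into $D$. Since $s$ may be arbitrarily small, (b) holds.
\end{proof}

To deduce Corollary \ref{cor1}, note that (b) is excluded by the essential singularity, and that $f(G)=V$ in case (a). So on each component of the preimage of a domain $V$, the mapping $f$ omits at most $q$ points of $V$. This proves the second assertion, because the Julia set is completely invariant \cite{BN}, which makes $U$ a component of the preimage of $V$.

For the first assertion, suppose that $f$ omits $a$ on a component $G$ of the preimage of a ball $V$ about $a$. Choose a ball $V'$ from a fixed countable base with $a\in V'\subseteq V$. Then $f(G)$ meets $V'$, and so $G$ contains a component $G'$ of the preimage of $V'$, on which $f$ omits $a$. There are only countably many pairs $(V',G')$, and each accounts for at most $q$ values $a$.

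\section{An analogue of the Wiman-Valiron covering theorem}\label{wv}

From now on $G$ is a direct tract with boundary value $R$, and $V=\{y\in\R^N:|y|>R\}$. Since $f$ is open, the maximum of $u$ over a closed ball is attained on the boundary sphere. Moreover, $M(r)$ is continuous and non-decreasing, and is strictly increasing where it exceeds $R$.

\begin{lem}\label{loglog}
Given $\theta>1$ and $H>0$, there exists $\tau\in(0,1)$, depending only on $N$, $K$, $\theta$ and $H$, with the following property. Suppose that $R<\tau$, that $u\geq1$ at some point of $\overline{B(z,1)}$, and that
\begin{equation}
\nu(B(z,\theta),0,t)\leq H\left(\log\frac et\right)^{N-1}\quad\hbox{for}\quad R<t\leq1.
\label{nubound}
\end{equation}
Then $u>\tau$ on some sphere $S(z,t)$ with $1<t<\theta$.
\end{lem}
\begin{proof}
Put $L=\log\log(e/\tau)$. Let $h=\log\log(e/u)$ where $\tau\leq u\leq1$, with $h=0$ where $u\geq1$ and $h=L$ where $u\leq\tau$. Since $R<\tau$, the function $h$ is constant near the complement of $G$, and it is continuous and belongs to $W^{1,N}_{\rm loc}(\R^N)$. Each sphere $S(z,t)$ with $t>1$ contains a zero of $h$. If the conclusion fails, then each of these spheres with $t<\theta$ also contains a point where $h=L$. Now (\ref{osc}), (\ref{energy}) and (\ref{nubound}) give
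$$
cL^N\log\theta\leq\int_{B(z,\theta)}|\nabla h|^N\leq K\omega H\int_\tau^1\frac{dt}{t\log(e/t)}=K\omega HL ,
$$
which is impossible if $\tau$ is small enough.
\end{proof}

We prove the first assertion of Theorem \ref{thm3}. After rescaling the domain and the target we may assume that $\rho=1$ and $M(r)=1$, so that $R\leq1/\Lambda$. Take $\Lambda>4\beta$, and write $B_t=B(x_r,t)$. Suppose that the assertion is false. Then $f$ omits on $G\cap B_5$ values $a_1,\ldots,a_{q+1}$ which satisfy $1/\beta\leq|a_j|\leq\beta$ and are at mutual distance at least $\varepsilon$.

We use only balls of radius $s=\min\{\varepsilon/3,1/(4\beta)\}$ centred in this ring. Any two of the centres can be joined in $\{y:|y|>1/(2\beta)\}$ by a polygonal path with a bounded number of edges, of length at most $2\beta$. So the constants $C'$ in Lemma \ref{compare} and (\ref{smt}) depend only on $N$, $K$, $\beta$ and $\varepsilon$, and the same will be true of all constants below.

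Fix one such ball $\Delta$, and put $t_i=5-2^{-i}$ for $i\geq0$. Since the $a_j$ are omitted, (\ref{smt}) and (\ref{qdef}) give
$$
A_\Delta(B_{t_i})\leq2^{-N-1}A_\Delta(B_{t_{i+1}})+C'2^{iN}.
$$
As $A_\Delta(B_5)$ is finite, iteration shows that $A_\Delta(B_4)\leq C'$. Cover the ring $\{y:1/2\leq|y|\leq1\}$ by a bounded number of our balls. By Lemma \ref{compare}, the integral of $n(B_3,y)$ over this ring is at most $C'$, and so $\nu(B_3,0,t')\leq C'$ for some $t'\in[1/2,1]$. It follows from (\ref{radial}) that (\ref{nubound}) holds with $z=x_r$, $\theta=2$ and a constant $H$ which does not depend on $\Lambda$.

Let $\tau$ be given by Lemma \ref{loglog}, and take $\Lambda>1/\tau$. Then $u>\tau$ on some sphere $S(x_r,t)$ with $1<t<2$. But $r\geq2$, so this sphere meets $\overline{B(0,r-1)}$, on which $u\leq1/\Lambda<\tau$. This is a contradiction.

It remains to prove (\ref{growth}). Let $G$ be transcendental. By Theorem \ref{thm1} some $y_0\in V$ is taken infinitely often, and $M(r)\to\infty$. If (\ref{growth}) fails, then there exist $\theta>1$, $P>1$ and arbitrarily large $r$ with $M(\theta^2r)\leq PM(r)$. For such $r$ consider the mapping $f(rx)/M(r)$. Its boundary value is $R/M(r)$, and it takes no value of modulus $2P$ in $B(0,\theta^2)$. So (\ref{radial}), with $t_1=2P$, shows that it satisfies (\ref{nubound}) with $z=0$ and with $H$ independent of $r$.

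For large $r$, Lemma \ref{loglog} gives a sphere $S(0,t)$, with $1<t<\theta$, on which the modulus of this mapping exceeds $\tau$. By (\ref{const}), its number of $y$-points in $B(0,t)$ is constant for $R/M(r)<|y|<\tau$. By (\ref{nubound}) this number is at most $H(\log(2e/\tau))^{N-1}$. Hence the number of $y_0$-points of $f$ in $B(0,r)$ is bounded for arbitrarily large $r$, a contradiction. This completes the proof of Theorem \ref{thm3}.

\section{Proof of Theorem \ref{thm4}}

The following lemma adapts the topological argument of \cite{RS,BFLM}. The point is that preimages are taken in $G$ only.

\begin{lem}\label{top}
Let $F_0,F_1,\ldots$ be unbounded closed connected subsets of $\R^N$, contained in $V$, with $f^{-1}(F_{k+1})\subseteq F_k$. Then the sets $f^{-k}(F_k)$ are closed and decreasing, and their intersection has no bounded component.
\end{lem}
\begin{proof}
Let $F\subseteq V$ be closed in $\R^N$, with no bounded component. Then $f^{-1}(F)$ is closed in $\R^N$, because $|f|\to R$ on the boundary of $G$. If it had a bounded component, it would contain a non-empty compact, relatively open set $Y$. Since $f$ is open, $f(Y)$ would be compact and relatively open in $F$, and so would contain a component of $F$. This is impossible.

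By induction, the sets $f^{-k}(F_k)$ are closed and have no bounded component, and they decrease by hypothesis. Adjoining $\infty$ to them gives a decreasing sequence of continua, whose intersection is a continuum containing $\infty$. Every component of the finite part of such a continuum is unbounded \cite[Lemma 3.1]{BFLM}.
\end{proof}

Taking $F_k=\{y:|y|\geq M^k(t)\}$ shows that $X(t)$ is closed and has no bounded component. Clearly $X(t)\subseteq I(f)$, and it remains to find a point of $X(t)$ satisfying (\ref{erem}).

Let $\Lambda$ be given by Theorem \ref{thm3} for $\beta=2$ and $\varepsilon=1/(3(q+2))$. For large $i$ define $r_i$ and $\rho_i$ by
$$
M(r_i)=\Lambda^i,\quad\rho_i=r_i-r_{i-1},
$$
so that $\rho_i=o(r_i)$ by (\ref{growth}). Call $i$ \emph{good} if $r_i+5\rho_i\leq r_{i+10}$.

If $i$ is not good then $\rho_{i+1}+\cdots+\rho_{i+10}<5\rho_i$, and so there exists $i'>i$ with $\rho_{i'}<\rho_i/2$ and $r_{i'}<r_i+5\rho_i$. Repeat this step for as long as the index is not good. The radii stay below $r_i+10\rho_i$, so the process stops, at a good index. Hence there are infinitely many good indices, and the ratio of successive good radii tends to $1$.

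Let $D_i$ be the closed ball of radius $5\rho_i$ about a point $x_{r_i}$ as in Theorem \ref{thm3}. For large $i$, choose $q+1$ good indices $j$ for which the ratios $r_j/M(r_i)$ are within $o(1)$ of the numbers $1+l/(q+2)$, $l=1,\ldots,q+1$. The corresponding balls $D_j$ lie in $\{y:M(r_i)\leq|y|\leq2M(r_i)\}$, and their mutual distances exceed $2\varepsilon M(r_i)$. So at least one of them misses the $q$ exceptional balls of Theorem \ref{thm3}.

Starting from a large good index $i_0$, we thus obtain an increasing sequence of good indices $i_k$ with
\begin{equation}
D_{i_{k+1}}\subseteq f(G\cap D_{i_k})\cap\{y:|y|\geq M(r_{i_k})\}.
\label{chain}
\end{equation}
The sets $\bigcap_{l\leq k}f^{-l}(D_{i_l})$ are compact, non-empty and decreasing. Hence there exists $x$ with $f^k(x)\in G\cap D_{i_k}$ for all $k\geq0$.

Put $t_k=r_{i_k}-5\rho_{i_k}$, where we may assume that $t_0\geq t$. Then (\ref{chain}) gives $t_{k+1}\geq M(t_k)$, so that $x\in X(t)$. Finally, since $i_k$ is good,
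$$
|f^{k+1}(x)|\geq M(r_{i_k})\geq\Lambda^{-10}M(r_{i_k}+5\rho_{i_k})\geq\Lambda^{-10}M(|f^k(x)|).
$$
This is (\ref{erem}), with $\delta=\Lambda^{-10}$.

\section{Proof of Theorem \ref{thm5}}

As in \cite{Dom,BFLM} we use an analogue of Bohr's theorem. The following weak form is enough, and needs only a modulus estimate.

\begin{lem}\label{bohr}
Let $T>1$, and let $r$ be so large that $B(0,r)\not\subseteq G$. If $F\subseteq V$ is closed in $\R^N$, connected and unbounded, and does not meet $f(G\cap B(0,Tr))$, then
$$
b=\min\{|y|:y\in F\}\geq M(r)\exp\bigl(-CK(\log T)^{1-N}\bigr).
$$
\end{lem}
\begin{proof}
We may assume that $b<M(r)$. The function $u$ takes every value between $R$ and $M(r)$ on $\overline{B(0,r)}$. So each sphere $S(0,t)$ with $b<t<M(r)$ meets both $f(G\cap\overline{B(0,r)})$ and $F$. By \cite[Theorem 10.12]{Vai}, the family of paths joining the first set to the second in the ring $\{y:b<|y|<M(r)\}$ has modulus at least $c\log(M(r)/b)$.

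By Lemma \ref{lift}, each of these paths has a lift which starts in $\overline{B(0,r)}$ and leaves $B(0,Tr)$. The family of such lifts has modulus at most $\omega(\log T)^{1-N}$, and Lemma \ref{vais} with $m=1$ completes the proof.
\end{proof}

Take $\log T=K^{1/N}$. If $C_1$ is large enough, then (\ref{J}) and Lemma \ref{bohr} give $t_0>2R$ with the following property: if $t\geq t_0$, and $F$ is as in the lemma and misses $f(G\cap B(0,t))$, then $|y|\geq2t$ on $F$.

Put $F_0=\{y:|y|\geq t_0\}$. Given a closed set $F_k$ with bounded complement, let $O_k$ be the bounded open set $f(G\setminus F_k)$, and let $F_{k+1}$ be the unbounded component of $\R^N\setminus(O_k\cup B(0,2R))$. Then $f^{-1}(F_{k+1})\subseteq F_k$, and by induction
\begin{equation}
|y|\geq2^kt_0\quad\hbox{for}\quad y\in F_k .
\label{Fk}
\end{equation}

If $y\in\partial F_{k+1}$ then $|y|>2R$, and so $y\in\partial O_k$. Thus $y=\lim f(x_m)$ with $x_m\in G\setminus F_k$, and we may assume that $x_m\to x$. Since $|y|>R$ we have $x\in G$ and $f(x)=y$, and since $y\notin O_k$ we have $x\in\partial F_k$. Therefore $\partial F_{k+1}\subseteq f(G\cap\partial F_k)$.

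It follows that each $f^{-k}(F_k)$ meets the compact set $\partial F_0$, and hence so does the intersection of these closed, decreasing sets. By Lemma \ref{top} the intersection has an unbounded component, and by (\ref{Fk}) it lies in $I(f)$. This proves Theorem \ref{thm5}.

\section{Two examples}\label{exa}

The first example is a variant of one in \cite{BFLM}. For $\lambda>0$ put $f(0)=0$ and
$$
f(x)=e^{\lambda x_1/|x|}(-x_1,-x_2,x_3,\ldots,x_N).
$$
Then $f^2$ is the identity, so that $I(f)$ is empty, while $M(r,f)=e^\lambda r$. Up to a similarity, $f'(x)$ is a shear of magnitude at most $\lambda$. Hence $f$ is $K$-quasiconformal with $K=(1+\lambda)^N$. So the right side of (\ref{J}) cannot be replaced by $\exp(K^{1/N}-1)$.

For the second example let $N=2$ and $\lambda\geq1$, and put $\phi(0)=0$ and
$$
\phi(z)=\frac{|z|\,z}{|\re z|+\lambda|\im z|},\quad f(z)=-e^{\phi(z)}.
$$
The mapping $\phi$ is bi-Lipschitz, and so $f$ is quasiregular. The right half-plane $G$ is a transcendental direct tract of $f$, with $R=1$ and $M(r)=e^r$, and on $G$ we have $\re\phi(z)=|z|-\lambda|\im\phi(z)|$. If both $z$ and $f(z)$ lie in $G$ then $|\im\phi(z)|>\pi/2$, and therefore
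$$
|f(z)|<e^{-\lambda\pi/2}M(|z|).
$$
Thus the constant $\delta$ in Theorem \ref{thm4} must depend on $K$, and (\ref{erem}) cannot be strengthened to the asymptotic equality which Eremenko obtained for entire functions.

\end{document}
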